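\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Quasi-isometries and the third nilpotent quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quotient of a simply connected nilpotent Lie group by the fourth term of its lower central series is a quasi-isometry invariant. In particular, simply connected nilpotent Lie groups of step at most three are quasi-isometric if and only if they are isomorphic.

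The obstruction to turning an ergodic quasi-isometry into an isomorphism of these quotients is cubic in the deviation of the map from its mean. We show that any quasi-isometry gives rise to an ergodic one whose deviation grows slowly enough for the obstruction to vanish.
\end{abstract}

\maketitle

\section{Introduction}

A long-standing conjecture asserts that quasi-isometric simply connected nilpotent Lie groups are isomorphic \cite{FM,Cornulier}. Pansu \cite{Pansu83,Pansu89} proved that such groups have isomorphic associated graded groups. This settles the conjecture in step at most two, where a group is isomorphic to its associated graded group.

From step three on, many groups can have the same associated graded group. Some can be distinguished by their Betti numbers (Shalom \cite{Shalom}) or their cohomology algebras (Sauer \cite{Sauer}, Gotfredsen--Kyed \cite{GK}), and others by their Dehn functions \cite{LPT,GLP}. There are also obstructions to $L^p$ measure equivalence \cite{DLT,LP}. To our knowledge, the conjecture has remained open even in step three. (The preprint \cite{Das} announces the full conjecture, but deduces it from the assertion that integrably measure equivalent nilpotent groups have isomorphic Malcev completions, which conflicts with the main theorem of \cite{DLT}.)

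Antonelli and Young \cite{AY} obtained the isomorphism of cohomology algebras by averaging pullbacks of forms. They pointed out that the conjecture would follow if the higher cohomology operations were preserved as well. In this paper we treat the first of these operations, the triple Massey product of classes of degree one, and use it to settle the conjecture in step three.

We first recall some notation from \cite{AY}. Let $G$ and $H$ be simply connected nilpotent Lie groups with Lie algebras $\g$ and $\h$. The group $G$ acts on the smooth maps $\phi\colon G\to H$ with bounded derivatives and $\phi(1)=1$ by $(\phi\cdot g)(h)=\phi(g)^{-1}\phi(gh)$. A map $\psi$ is \emph{ergodic} if its translates by large balls equidistribute toward an ergodic measure. If $\psi$ is an ergodic quasi-isometry, then averaging pullbacks gives an isomorphism $\overline{\psi^*}\colon H^*(\h)\to H^*(\g)$ \cite[Theorem 1.1]{AY}. We write $\gamma_1=\g$, $\gamma_{k+1}=[\g,\gamma_k]$ for the lower central series.

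\begin{thm}\label{thm:main}
Let $G$ and $H$ be quasi-isometric simply connected nilpotent Lie groups of any step. Then there are an ergodic quasi-isometry $\psi\colon G\to H$ and an isomorphism
$$\rho\colon\g/\gamma_4(\g)\to\h/\gamma_4(\h)$$
such that $\rho^*=\overline{\psi^*}$ on $H^1(\h)$.
\end{thm}

\begin{cor}\label{cor:three}
Two simply connected nilpotent Lie groups, one of which has step at most three, are quasi-isometric if and only if they are isomorphic. Two finitely generated torsion-free nilpotent groups of step at most three are quasi-isometric if and only if their real Malcev completions are isomorphic.
\end{cor}

\begin{cor}\label{cor:massey}
Let $\psi$ be as in Theorem~\ref{thm:main} and let $a,b,c\in H^1(\h)$. The Massey product $\langle a,b,c\rangle$ is defined if and only if $\langle\overline{\psi^*}a,\overline{\psi^*}b,\overline{\psi^*}c\rangle$ is defined, and one contains zero if and only if the other does.
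\end{cor}

We do not prove the conjecture in step four or higher.

Theorem~\ref{thm:main} rests on a rate of convergence. Let $V=\h/\gamma_2(\h)$ and let $x^\phi(g)\in V$ be the image of $\phi(g)$. If $\nu$ is an invariant probability measure on a compact set of maps, then $A(g)=\int x^\phi(g)\,\ud\nu(\phi)$ is a homomorphism from $G$ to $V$, and we call $v=x-A$ the \emph{deviation}. When $\nu$ is ergodic, the deviation is sublinear, but it can be arbitrarily close to linear. We show that for a suitable $\nu$ its coordinates cannot all be large.

\begin{prop}\label{prop:holder}
If $G$ and $H$ are quasi-isometric, then there are an ergodic measure $\nu$ on a compact set of smooth quasi-isometries, a basis $e_1,\dots,e_n$ of $V$, and exponents $\beta_1,\dots,\beta_n\in[\frac12,1]$ with the following properties.
\begin{enumerate}
\item If $[[e_a,e_b],e_c]\ne0$ in $\gamma_3(\h)/\gamma_4(\h)$, then $\beta_a+\beta_b+\beta_c\le2$.
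\item If $r\in4^\N$ and $g$ is within distance $r$ of $1$, then $\|v_j(g)\|_{L^\infty(\nu)}\le Cr^{\beta_j}$.
\item If in addition $\beta_j<1$, then $\|v_j(g)\|_{L^2(\nu)}\le r^{\beta_j}\varepsilon(r)$, where $\sum_r\varepsilon(r)^2<\infty$.
\end{enumerate}
\end{prop}

The obstruction to lifting $A$ to a homomorphism into $\h/\gamma_4(\h)$ is cubic in $v$ and contains two derivatives. The threshold $2$ in (1) is exactly what is needed for it to vanish. This is parallel to Onsager's criterion for conservation of energy in the Euler equations, and our argument is modeled on the proofs of that criterion in \cite{CET,CCFS}.

\subsection*{Outline of paper}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:obstruction} we compute the obstruction and show that it vanishes under the conclusions of Proposition~\ref{prop:holder}.

The rest of the paper proves that proposition. The linearized equation for $v$ may have infinitely many independent solutions, as it does for the Engel group. In Section~\ref{sec:weights} we attach canonical weights to $V$, in the spirit of Kempf's optimal filtration \cite{Kempf,RR}. After a corresponding anisotropic rescaling, the linearized equation has only polynomial solutions. In Section~\ref{sec:separation} we show that quasi-isometries respect the weights up to a polynomially small error, and in Section~\ref{sec:equation} we write down the rescaled nonlinear equation.

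In Section~\ref{sec:extremal} we choose $\nu$ and obtain some polynomial rate of convergence. The choice is extremal. Extreme points of the set of mean derivatives were used for other purposes by Mukherjee--Samanta--Thandar \cite{MST} and Burago \cite{Burago}, and the principle that a gradient cannot oscillate near an extreme point is familiar from the theory of differential inclusions \cite{Kirchheim}. Finally, in Section~\ref{sec:proof}, we improve the rate to the critical one and prove the main results.

\section{Preliminaries}\label{sec:prelim}

Fix quasi-isometric groups $G$ and $H$. By the proof of \cite[Theorem 1.3]{AY}, there is a smooth quasi-isometry $G\to H$ that fixes the identity and has bounded derivatives of all orders. Let $\Omega$ be the closure of its orbit. This is a compact metrizable $G$--space, and its elements are quasi-isometries with common constants. We call functions on $\Omega$ \emph{stationary}. Given $\phi\in\Omega$, we regard a stationary function $q$ as the function $g\mapsto q(\phi\cdot g)$ on $G$.

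We use two theorems of Pansu \cite{Pansu83,Pansu89}. First, any sequence of elements of $\Omega$, rescaled by factors tending to infinity, subconverges to a bilipschitz homeomorphism between the associated Carnot groups. Second, a Lipschitz map between Carnot groups is differentiable almost everywhere. Its differentials are graded homomorphisms, and they are isomorphisms if the map is a bilipschitz homeomorphism.

Let $\kk=\h/\gamma_4(\h)$. Choosing complements, we write $\kk=V\oplus V_2\oplus V_3$, and we denote the associated graded bracket on this space by $[\cdot,\cdot]$. The bracket of $\kk$ is then $[a,b]+\Gamma(a,b)$, where $\Gamma\colon\wedge^2V\to V_3$. Let
$$B\colon V\times V\times V\to V_3,\qquad B(a,b,c)=[[a,b],c].$$
The Maurer--Cartan form of $H$, pulled back by $\phi$ and projected to $\kk$, is a form $\omega=\omega_1+\omega_2+\omega_3$ on $\g$ with bounded stationary coefficients. It satisfies $\omega_1=\ud x$ and
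\begin{equation}\label{eq:MC}
\ud\omega_2+\tfrac12[\omega_1,\omega_1]=0,\qquad \ud\omega_3+[\omega_1,\omega_2]+\tfrac12\Gamma(\omega_1,\omega_1)=0.
\end{equation}
We identify homomorphisms into vector spaces with their derivatives, so that $A=\int\omega_1\,\ud\nu$.

Let $X_1,\dots,X_n$ be a basis of a complement of $\gamma_2(\g)$, to be specified in Section~\ref{sec:weights}. Let $\F$ be the free nilpotent Lie group on these generators whose step is the larger of $3$ and the step of $G$, and let $\f$ be its Lie algebra. We pull back all functions on $G$ to $\F$. A \emph{segment} is a path $t\mapsto he^{tX_i}$. Any point of $\F$ of Carnot--Carath\'eodory norm at most $r$ is joined to $1$ by a bounded number of segments of length $O(r)$.

For a multi-index $I$, let $X_I=X_{i_1}\cdots X_{i_{|I|}}$. A distribution killed by all $X_I$ with $|I|=M$ is a polynomial of degree less than $M$ in the standard grading of $\F$. We say that a family of distributions is $O(s)$ if its pairing with each test function is $O(s)$, with a constant independent of $\phi$ and of the scale. The symbol $\varepsilon(r)$ denotes a square-summable sequence indexed by $r\in4^\N$, which may change from line to line.

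The next two lemmas are versions of standard facts from \cite{FS} and \cite{Young}.

\begin{lemma}\label{lem:moments}
If $\chi\in C_c^\infty(\F)$ is orthogonal to the polynomials of degree less than $M$, then $\chi=\sum_{|I|=M}X_I\chi_I$ for some $\chi_I\in C_c^\infty(\F)$.
\end{lemma}
\begin{proof}
It suffices to show that a linear functional $\Lambda$ on $C_c^\infty(\F)$ that vanishes on all such sums is given by a polynomial of degree less than $M$. For $M=1$, this holds because compactly supported de Rham cohomology is one-dimensional in top degree and the $X_i$ generate $\f$. In general, the functionals $\Lambda\circ X$, $X\in\f$, are given by polynomials by induction, and these are the coefficients of a closed $1$--form. Taking a primitive and using the case $M=1$, we see that $\Lambda$ is given by a smooth function. This function is killed by all $X_I$ with $|I|=M$.
\end{proof}

\begin{lemma}\label{lem:young}
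Fix $k$ and $\chi\in C_c^\infty(\F)$, and let $\partial_ta(h)=a(he^{tX_k})-a(h)$. For locally Lipschitz functions $a$ and $b$,
$$\int\chi\,a\,X_kb=-\sum_{t<1}\int\chi\,\frac{\partial_{-t}a\;\partial_tb}{2t}+O\Big(\|a\|\sum_{t\le1}\|\partial_tb\|\Big),$$
where $t$ runs over powers of $2$ and $\|\cdot\|$ is the supremum on a fixed compact set.
\end{lemma}
\begin{proof}
Let $I_t=t^{-1}\int\chi\,a\,\partial_tb$, which tends to the left side as $t\to0$. Since $\partial_{2t}=2\partial_t+\partial_t^2$, we have $I_t-I_{2t}=-(2t)^{-1}\int\partial_{-t}(\chi a)\,\partial_tb$. Now use $\partial_{-t}(\chi a)=\chi\,\partial_{-t}a+O(t\|a\|)$ and sum over $t$.
\end{proof}

The same series shows that $aX_kb$ is weakly continuous under uniform convergence of functions that are uniformly H\"older along segments with an exponent greater than $\frac12$. Likewise, iterated integrals of paths are continuous under such convergence \cite{Young}.

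\section{The cubic obstruction}\label{sec:obstruction}

In this section we prove that the estimates of Proposition~\ref{prop:holder} are enough to construct a homomorphism.

\begin{prop}\label{prop:lift}
If an ergodic measure $\nu$ on $\Omega$ satisfies the conclusions of Proposition~\ref{prop:holder}, then there is a homomorphism $\g\to\kk$ whose $V$--component is $A$.
\end{prop}

Let $\E$ denote integration against $\nu$, and let $\mathcal S$ be the algebra of smooth vectors for the action of $G$ on $L^\infty(\nu)$. Then $\E\colon C^*(\g;\mathcal S)\to C^*(\g)$ commutes with $\ud$. We first need an explicit form of the vanishing of reduced cohomology \cite{Blanc,Shalom} in degree one.

\begin{lemma}\label{lem:PN}
There are operators $P_N$ that commute with $G$, are uniformly bounded on $L^2(\nu)$ and $L^\infty(\nu)$, and converge strongly to $1-\E$ on $L^2(\nu)$, with the following property. To each closed $\alpha\in C^1(\g;\mathcal S)$ with $\E\alpha=0$ one can assign $I_N\alpha\in\mathcal S$ so that
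$$\ud I_N\alpha=P_N\alpha,\qquad\E I_N\alpha=0,\qquad\E\big((I_N\alpha)\beta\big)=-\E\big((I_N\beta)\alpha\big).$$
\end{lemma}
\begin{proof}
Choose a basis $U_1,U_2,\dots$ of $\g$ with $[\g,U_k]\subset\spn(U_1,\dots,U_{k-1})$. Let $E_k$ be the conditional expectation onto the functions invariant under $U_1,\dots,U_k$, and let $M_k$ be the average of $e^{tU_k}$ over $|t|\le N$. By Taylor's formula, $1-M_k=U_k^2L_k$, where $L_k$ is the integral of $e^{tU_k}$ against an even, bounded, compactly supported function. Each $E_k$ commutes with $G$, and on the range of $E_{k-1}$ so do $U_k$, $M_k$ and $L_k$. Let
$$P_N=\sum_k(1-M_k)E_{k-1},\qquad I_N\alpha=\sum_kU_kL_kE_{k-1}\alpha(U_k).$$
By the mean ergodic theorem, $P_N\to\sum_k(E_{k-1}-E_k)=1-\E$.

The form $\alpha'=E_{k-1}\alpha$ is closed, so $X\alpha'(U_j)-U_j\alpha'(X)=\alpha'([X,U_j])$. By induction on $j<k$, the function $\alpha'(U_j)$ is $G$--invariant, and hence zero. Thus $X\alpha'(U_k)=U_k\alpha'(X)$, which gives $\ud I_N\alpha=P_N\alpha$. It also shows that the $k$th term of $\E((I_N\alpha)\beta(X))$ is $-\E(L_k\alpha'(U_k)\cdot X\beta'(U_k))$. This is antisymmetric in $\alpha$ and $\beta$, because $L_k$ is self-adjoint and $X$ is skew-adjoint.
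\end{proof}

Let $\xi=\omega_1-A=\ud v$, and let $u_N=I_N\xi\in\mathcal S\otimes V$. The obstruction will turn out to be the limit in the next lemma.

\begin{lemma}\label{lem:flux}
For every $2$--cycle $z\in\wedge^2\g$, we have $\lim_N\E[u_N,[\xi,\xi]](z)=0$.
\end{lemma}
\begin{proof}
For $V$--valued $q,\alpha,\beta$, let $\cT(q,\alpha,\beta)=\E[q,[\alpha,\beta]](z)$. This is a combination of the scalar expressions $t(q_a,\alpha_b,\beta_c)=\E(q_a\,\alpha_b\wedge\beta_c)(z)$ over the triples with $[e_a,[e_b,e_c]]\ne0$. Since $z$ is a cycle, we can integrate by parts: if $q,q'\in\mathcal S$ and $\beta$ is closed, then
\begin{equation}\label{eq:parts}
t(q,\ud q',\beta)=-t(q',\ud q,\beta).
\end{equation}
So $t(q,\ud q',\ud q'')$ is alternating, and the Jacobi identity gives $\cT(q,\ud q,\ud q)=0$ for all $q\in\mathcal S\otimes V$.

Let $\varphi_r$ be the image of a smooth, compactly supported probability density on $\F$ under the standard dilation by $r\in4^\N$. Define
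$$\eta_r=\int v(h)\varphi_r(h)\,\ud h\in\mathcal S\otimes V,\qquad\xi_r=\xi+\ud\eta_r,\qquad\zeta_r=\eta_r-\eta_{4r}.$$
Then $\xi_r$ is the differential of the mollification of $v$ at scale $r$. Its coefficients are integrals of $v$ against right-invariant derivatives of $\varphi_r$, which have $L^1$ norm $O(1/r)$. Therefore the $j$th components of $\zeta_r$ and of $r\xi_r$ satisfy the bounds in (2) and (3) of Proposition~\ref{prop:holder}.

Write $u=u_N$ and $u^r=u+P_N\eta_r$, so that $\ud u^r=P_N\xi_r$. Since $P_Nv(h)=h\cdot u-u$, the function $u^r$ is an average of translates of $u$. In particular, it is bounded uniformly in $r$ when $N$ is fixed.

We first claim that for fixed $r$,
\begin{equation}\label{eq:low}
\cT(u,\xi,\xi)-\cT(u^r,\xi_r,\xi_r)\to0\quad\text{as }N\to\infty.
\end{equation}
The negative of this difference is
$$\cT(P_N\eta_r,\xi,\xi)+\cT(u^r,\ud\eta_r,\xi)+\cT(u^r,\xi_r,\ud\eta_r).$$
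By \eqref{eq:parts}, this depends on $u^r$ only through $P_N\xi_r$, so it converges as $N\to\infty$. Replacing $\xi,\xi_r,\ud\eta_r$ in the last two arguments by their images under $P_N$ does not change the limit, since these images are uniformly bounded and converge in $L^2$. After this replacement, the expression equals $\cT(u^r,\ud u^r,\ud u^r)-\cT(u,\ud u,\ud u)=0$. This proves \eqref{eq:low}.

Next, $\cT(u^r,\xi_r,\xi_r)-\cT(u^{4r},\xi_{4r},\xi_{4r})$ equals
$$\cT(P_N\zeta_r,\xi_r,\xi_r)+\cT(u^{4r},\ud\zeta_r,\xi_r)+\cT(u^{4r},\xi_{4r},\ud\zeta_r).$$
By \eqref{eq:parts}, each scalar term is the mean of a product of one component of $\zeta_r$ and two components of $\xi_r$ or $\xi_{4r}$, with $P_N$ applied to one of the factors. The three exponents have sum at most $2$, so at least two of them are less than $1$. We estimate those two factors in $L^2$ and the third in $L^\infty$. The term is then at most $r^{\beta_a+\beta_b+\beta_c-2}\varepsilon(r)^2\le\varepsilon(r)^2$, uniformly in $N$.

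For fixed $N$, we have $\cT(u^r,\xi_r,\xi_r)\to0$ as $r\to\infty$, since each scalar term contains a component of $\xi_r$ with exponent less than $1$. Hence $|\cT(u^r,\xi_r,\xi_r)|\le\sum_{s\ge r}\varepsilon(s)^2$ for all $N$. Together with \eqref{eq:low}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $\rho_2^N=\E\omega_2+\frac12\E[u_N,\xi]$. By \eqref{eq:MC},
$$\ud\rho_2^N=-\tfrac12[A,A]-\tfrac12\E[\xi-P_N\xi,\xi]\longrightarrow-\tfrac12[A,A].$$
By finite-dimensionality, the affine space $Z$ of solutions $\rho_2\in C^1(\g)\otimes V_2$ of $\ud\rho_2+\frac12[A,A]=0$ is nonempty, and $\dist(\rho_2^N,Z)\to0$.

Write $\equiv$ for equality modulo coboundaries in $C^2(\g)\otimes V_3$. We have $\E\Gamma(\xi,\xi)=\lim_N\ud\,\E\Gamma(u_N,\xi)\equiv0$. So the mean of the second equation in \eqref{eq:MC} gives
$$[A,\E\omega_2]+\E[\ud u_N,\omega_2]+\tfrac12\Gamma(A,A)\equiv o(1).$$
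Moreover, since $\E u_N=0$,
$$\E[\ud u_N,\omega_2]\equiv\tfrac12\E[u_N,[\omega_1,\omega_1]]=\E[u_N,[A,\xi]]+\tfrac12\E[u_N,[\xi,\xi]].$$
By Lemma~\ref{lem:PN}, $\E(u_{N,a}\xi_b)$ is antisymmetric in $a$ and $b$. The identity $[e_a,[e_c,e_b]]-[e_b,[e_c,e_a]]=[e_c,[e_a,e_b]]$ therefore gives $\E[u_N,[A,\xi]]=\frac12[A,\E[u_N,\xi]]$. Combining these equations with Lemma~\ref{lem:flux}, we find
$$[A,\rho_2^N]+\tfrac12\Gamma(A,A)\equiv-\tfrac12\E[u_N,[\xi,\xi]]+o(1)\equiv o(1).$$
The classes of $[A,\rho_2]+\frac12\Gamma(A,A)$ with $\rho_2\in Z$ form an affine subspace of a finite-dimensional space. Zero is in its closure, so it contains zero. Thus there are $\rho_2\in Z$ and $\rho_3$ with $\ud\rho_3+[A,\rho_2]+\frac12\Gamma(A,A)=0$, and $A+\rho_2+\rho_3$ is a homomorphism.
\end{proof}

\section{The optimal weighting}\label{sec:weights}

We now attach weights to $V$ and show that they make the linearized equation for $v$ a system of finite type.

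Let $V_0=\{a\in V:B(a,\cdot,\cdot)=0\}$. By antisymmetry and the Jacobi identity, $B$ vanishes when any argument lies in $V_0$. So $[V_2,V_0]=0$, and $B$ descends to $W=V/V_0$. If $W=0$, then Proposition~\ref{prop:holder} holds for any ergodic $\nu$ with all $\beta_j=1$, so we assume $W\ne0$.

A \emph{weighting} of $W$ is a filtration $W^{\ge s}=\spn\{e_j:w_j\ge s\}$, where $e_1,\dots,e_m$ is a basis and $w_j\in[0,1]$. It is \emph{admissible} for $B$ if $B(W^{\ge s},W^{\ge s'},W^{\ge s''})=0$ whenever $s+s'+s''>1$. Its \emph{energy} is $\sum_j(w_j-w_j^2/8)$. The summand is strictly concave, and its derivative lies in $[\frac34,1]$.

Only finitely many patterns of nonzero coefficients $B(e_a,e_b,e_c)$ occur as the basis varies, and each pattern defines a compact polytope of admissible weights. So there is an admissible weighting of maximal energy. We fix one, together with an adapted basis, which grades $W$. For $\tau\ge1$, let
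$$B_\tau(e_a,e_b,e_c)=\tau^{w_a+w_b+w_c-1}B(e_a,e_b,e_c),\qquad B_0=\lim_{\tau\to\infty}B_\tau.$$
Then $B_0$ is the part of $B$ of weight $1$. It is antisymmetric in its first two arguments and satisfies the Jacobi identity.

\begin{lemma}\label{lem:optimal}
\begin{enumerate}
\item Any other weighting that is admissible for $B$ or for $B_0$ has smaller energy.
\item If $a\in W$ and $B_0(a,\cdot,\cdot)=0$, then $a=0$.
\item Suppose that $a\in W_\C$, $\lambda\in W_\C^*$ and $f\in(V_3)_\C$ are nonzero and that $B_0(a,\cdot,\cdot)=\lambda\otimes\lambda\,f$. Then $\lambda$ has weight $0$ and $a$ has weight $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that a different such weighting has at least the same energy. Any two filtrations have a common adapted basis. Let $w$ and $w'$ be the two weight vectors in such a basis. The forms $B$ and $B_0$ agree on triples of $w$--weight $1$, so if $B$ is nonzero on such a triple, its $w'$--weight is at most $1$. All other triples on which $B$ is nonzero have $w$--weight less than $1$. Thus $(1-t)w+tw'$ is admissible for $B$ when $t>0$ is small. It has larger energy by strict concavity, a contradiction.

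(2) Suppose $a\ne0$. We may take $a$ to be homogeneous, and $B_0$ vanishes when $a$ is any of its arguments. If $a$ has weight less than $1$, we can raise this weight slightly, contradicting (1). If $a$ has weight $1$, then $B(a,\cdot,\cdot)=B_0(a,\cdot,\cdot)=0$, contradicting the definition of $W$.

(3) Let $\lambda'$ be the component of $\lambda$ of highest weight $s$, and let $a'$ be the component of $a$ of weight $1-2s$. Then $B_0(a',\cdot,\cdot)=\lambda'\otimes\lambda'f$. By (2), it suffices to show that $s=0$.

Let $T\subset W$ and $\Lambda\subset W^*$ be spanned by the real and imaginary parts of $a'$ and of $\lambda'$. If $\dim T=1$, then $\ker\lambda'$ is the kernel of a real form, so $\dim\Lambda=1$. Thus $\dim\Lambda\le\dim T$ in all cases. For $t\in T$, the form $B_0(t,\cdot,\cdot)$ is symmetric, so $B_0(\cdot,\cdot,t)=0$ by the Jacobi identity. In particular $\lambda'(t)=0$. We may therefore choose a homogeneous basis that contains a basis of $T$ and whose dual basis contains a basis of $\Lambda$.

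Suppose $s>0$. Raise the weights of the vectors in $T$ by $2\delta$, and lower the weights of the vectors dual to $\Lambda$ by $\delta$. If $B_0$ is nonzero on a triple containing a vector in $T$, then the other two vectors are dual to $\Lambda$. So the new weighting is admissible for $B_0$ when $\delta$ is small. Its energy exceeds the old one by at least $(\frac32\dim T-\dim\Lambda)\delta>0$, contradicting (1).
\end{proof}

Lift $e_1,\dots,e_m$ to $V$, complete them by a basis $e_{m+1},\dots,e_n$ of $V_0$, and set $w_i=1$ for $i>m$. Choose the $X_i$ so that some isomorphism of the associated graded algebras sends $X_i$ to $e_i$. Then
\begin{equation}\label{eq:source}
[[X_a,X_b],X_c]\in\gamma_4(\g)\qquad\text{if }w_a+w_b+w_c>1.
\end{equation}
By Lemma~\ref{lem:optimal}(1), the weighting is canonical. Hence \emph{every} isomorphism of the associated graded algebras sends $\spn\{X_i:i>m\}$ to $V_0$ and sends $\spn\{X_i:w_i\ge s\}$ to $\spn\{e_i:w_i\ge s\}$.

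Fix $\theta>0$ smaller than every positive number of the form $w_i-w_j$ or $1\pm w_a\pm w_b\pm w_c$. We call a homomorphism $A_0\colon\F\to W$ \emph{diagonal} if each $A_0X_i$ is homogeneous of weight $w_i$. The next proposition is a variant of the rank-one criterion for rigidity of Carnot groups \cite{OW}.

\begin{prop}\label{prop:finite}
Let $A_0$ be diagonal and surjective. There is an $M\ge1$ such that for each $I$ with $|I|=M$ there are left-invariant matrix differential operators $P_{ki}$ and $P'_{ij}$ with
$$X_Iv=\sum_{k,i}P_{ki}\big(X_kX_if-B_0(v,A_0X_k,A_0X_i)\big)+\sum_{w_i=0,\;w_j=1}P'_{ij}X_iv_j$$
for all distributions $v$ and $f$ on $\F$ with values in $W$ and $V_3$.
\end{prop}
\begin{proof}
Let $\mathcal M$ be the graded $U(\f)$--module generated by the components of $f$ in degree $0$ and of $v$ in degree $2$, subject to the relations
$$X_kX_if=B_0(v,A_0X_k,A_0X_i),\qquad X_iv_j=0\quad(w_i=0,\ w_j=1).$$
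It suffices to show that $\dim\mathcal M<\infty$.

First consider $\mathcal M/[\f,\f]\mathcal M$, which is a module over a polynomial ring. By the Nullstellensatz, it is finite-dimensional provided that the equations
$$\lambda_k\lambda_if=B_0(v,A_0X_k,A_0X_i),\qquad\lambda_iv_j=0\quad(w_i=0,\ w_j=1)$$
have no complex solution with $\lambda\ne0$ and $(f,v)\ne0$. For such a solution, $f\ne0$ by Lemma~\ref{lem:optimal}(2), so $v\neq0$ and $\lambda$ factors through $A_0$. By Lemma~\ref{lem:optimal}(3), $\lambda$ has weight $0$ and $v$ has weight $1$, which contradicts the second set of equations.

Now pass through a central series of $\f$ that refines $[\f,\f]$ by graded ideals with one-dimensional quotients. At each stage we have a finitely generated graded module $\mathcal M'$ and a homogeneous $Z\in[\f,\f]$ that acts centrally, with $\dim\mathcal M'/Z\mathcal M'<\infty$. Then $\mathcal M'$ is finitely generated over $\R[Z]$. If it were infinite-dimensional, $\mathcal M'/(Z-1)\mathcal M'$ would be a nonzero finite-dimensional module on which a sum of commutators acts as the identity. Taking traces shows that this is impossible.
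\end{proof}

\section{Separation of weights}\label{sec:separation}

For $i\le n$ and $j\le m$, let
$$D_{ij}(s)=\max\{|x^\phi_j(e^{tX_i})|:\phi\in\Omega,\ |t|\le s\}.$$
Clearly $D_{ij}(s)\le Cs$. We call $(i,j)$ a \emph{lower pair} if $w_j<w_i$. In this section we prove the following estimate.

\begin{prop}\label{prop:separation}
There is a $\kappa_0\in(0,\frac14]$ such that $D_{ij}(s)\le Cs^{1-\kappa_0}$ for all lower pairs and all $s>0$.
\end{prop}

We begin with the qualitative statement, which follows from Pansu's theorems.

\begin{lemma}\label{lem:pansu}
\begin{enumerate}
\item For lower pairs, $D_{ij}(s)=o(s)$ as $s\to\infty$.
\item There is a $c>0$ such that for every weight $w$, every unit vector $X$ in $\spn\{X_i:i\le m,\ w_i=w\}$, every $\phi\in\Omega$ and all large $s$,
$$\max\{|x_j(e^{tX})|:0\le t\le s,\ j\le m,\ w_j=w\}\ge cs.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi$ be a limit of rescalings of elements of $\Omega$. Its differentials preserve the canonical subspaces. So for a lower pair, the $j$th coordinate of $\Psi$ is constant along almost every $X_i$--line, and by continuity along every one. Compactness gives (1).

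If (2) fails, some $\Psi$ maps a horizontal segment through $1$ with such a direction $X$ to a horizontal curve tangent to $V'=V_0+\spn\{e_j:w_j>w\}$. This curve lies in the subgroup generated by $V'$. Let $U'$ be the canonical subspace for $G$ that corresponds to $V'$. By the previous argument, the first-layer part of $\Psi^{-1}$ is constant modulo $U'$ on that subgroup. Hence $X\in U'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:separation}]
For $\tau\in2^\N$, let $r(\tau)$ be the supremum of $1$ and of all $r$ such that $D_{ij}(r\tau^{w_i})\ge r\tau^{w_j}$ for some lower pair. It is finite by Lemma~\ref{lem:pansu}(1). If $s/\tau>r(\tau)$, then $D_{ij}(s)\le s\tau^{-\theta}$. So the proposition holds if $r(\tau)$ grows at most polynomially.

Suppose it does not. Then for each $N\ge3$ there is a $\tau\ge N$ such that $r=r(\tau)$ satisfies
$$r\ge\tau^N,\qquad r(2^{-l}\tau)\le2^{-lN}r\quad\text{whenever }1\le2^l\le\tau.$$
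Let $\Lambda$ be the automorphism of $\F$ with $\Lambda X_i=r\tau^{w_i}X_i$, and define $y^N\colon\F\to W$ by $y_j^N=(r\tau^{w_j})^{-1}x_j^\phi\circ\Lambda$. We choose $\phi\in\Omega$ so that $|y_j^N(e^{tX_i})|\ge1$ for some lower pair and some $|t|\le1$.

We estimate the oscillation of $y_j^N$ on an $X_i$--segment of length $t\le1$. If $w_j\ge w_i$, it is at most $C\tau^{w_i-w_j}t$. For a lower pair, let $l\ge1$ be minimal with $2^{-lN}<t$. If $2^l\le\tau$, then $2^{lw_i}tr>r(2^{-l}\tau)$, so the oscillation is at most $2^lt$. If $2^l>\tau$, it is at most $C\tau t\le C2^lt$. In both cases it is at most $Ct^{1-1/N}$. A subsequence therefore converges locally uniformly to a Lipschitz map $y\colon\F\to W$.

Let $L$ be the differential of $y$ at a point of differentiability. Then $L$ is block triangular with respect to the weights, and by Lemma~\ref{lem:pansu}(2) its diagonal blocks are invertible on $\spn(X_1,\dots,X_m)$. So the subspaces $L(\spn\{X_i:w_i\ge s\})$ form a weighting of $W$ whose energy is at least that of the optimal one. We claim that this weighting is admissible for $B_0$. By Lemma~\ref{lem:optimal}(1), it then equals the optimal one, so $(LX_i)_j=0$ for all lower pairs. This holds almost everywhere, so $y_j$ is constant along $X_i$--lines, contrary to the choice of $\phi$.

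To prove the claim, let $w_a+w_b+w_c>1$ and $P=[[X_a,X_b],X_c]\in\f$. For a Lipschitz path $\zeta$ in $W$, let
$$\mathcal I_B(\zeta)=\frac16\int_{t_1<t_2<t_3}\Big(B\big(\dot\zeta(t_1),\dot\zeta(t_2),\dot\zeta(t_3)\big)+B\big(\dot\zeta(t_3),\dot\zeta(t_2),\dot\zeta(t_1)\big)\Big)$$
be the third term of the Magnus expansion. Let $\sigma$ be a concatenation of segments from some $h\in\F$ to $he^{sP}$. The path $\Lambda\sigma$ has length $O(r\tau)$. By the Magnus expansion, the increment of $\phi$ along it has $V_3$--coordinate
$$\mathcal I_B(x\circ\Lambda\sigma)+O((r\tau)^2)=r^3\tau\,\mathcal I_{B_\tau}(y^N\circ\sigma)+O((r\tau)^2).$$
On the other hand, by \eqref{eq:source}, the endpoints of $\Lambda\sigma$ are at distance $O((r\tau)^{3/4})$ in $G$. So this coordinate is $O((r\tau)^{9/4})$. Since $\tau\le r^{1/N}$ and the paths $y^N\circ\sigma$ are uniformly $\frac23$--H\"older, we obtain $\mathcal I_{B_0}(y\circ\sigma)=0$. Shrinking $\sigma$ to the point of differentiability gives $B_0(LX_a,LX_b,LX_c)=0$, as claimed.
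\end{proof}

\section{The rescaled structure equation}\label{sec:equation}

In this section we derive the nonlinear equation that will be used in the rest of the paper. Let $A\colon\F\to V$ be any homomorphism, let $b\in V$, and let $v=x-A+b$.

\begin{lemma}\label{lem:structure}
There is a function $f\colon\F\to V_3$ such that
\begin{multline*}
X_kX_if=B(v,AX_k+\tfrac12X_kv,AX_i)-X_kB(v,\tfrac12AX_i+\tfrac13X_iv,v)\\+[\omega_2(X_k),AX_i]+X_kS_i,
\end{multline*}
where $S_i=[v,\omega_2(X_i)]+\omega_3(X_i)+\Gamma(v,AX_i+\frac12X_iv)$.
\end{lemma}
\begin{proof}
Let $\Phi\colon\F\to\exp\kk$ be the map induced by $\phi$. Since $\F$ is free, there is a homomorphism $\rho\colon\F\to\exp\kk$ whose derivative sends $X_i$ to $AX_i\in V\subset\kk$. Let $u=\rho^{-1}e^b\Phi$ and write $\log u=v+y+z$, with $y\in V_2$ and $z\in V_3$. On the generators $X_i$, we have $u^{-1}\ud u=\omega-\mathrm{Ad}(u^{-1})A$. The components of this identity in $V_2$ and $V_3$ are
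\begin{align*}
\ud y&=[v,A+\tfrac12\ud v]+\omega_2,\\
\ud z&=\tfrac12[v,\ud y]+\tfrac12[y,\ud v]-\tfrac16[v,[v,\ud v]]+[y,A]-\tfrac12[v,[v,A]]+\omega_3+\Gamma(v,A+\tfrac12\ud v).
\end{align*}
Let $f=z-\frac12[y,v]$. Substituting the first equation into the second gives
$$X_if=[y,AX_i]+[v,[v,\tfrac12AX_i+\tfrac13X_iv]]+S_i.$$
Now apply $X_k$ and use the first equation again.
\end{proof}

Given $\kappa\in(0,\frac12]$, let $d_i=1+\kappa w_i$, and let $\Delta_r$ be the automorphism of $\F$ with $\Delta_rX_i=r^{d_i}X_i$. For a function $v$ with values in $V$ or $W$, define $v^r\colon\F\to W$ by
$$v_j^r=r^{-d_j}v_j\circ\Delta_r,\qquad j\le m.$$
Diagonal homomorphisms are fixed by this rescaling.

Let $r\ge1$ and $\tau=r^\kappa$, and let $A_0$ be diagonal and surjective. We apply Proposition~\ref{prop:finite} to $v^r$ and $r^{-3-\kappa}f\circ\Delta_r$. For $|I|=M$, we obtain
\begin{equation}\label{eq:star}
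X_Iv^r=\sum_{k,i}P_{ki}(\mathcal N_{ki}+\mathcal L_{ki}+\mathcal C_{ki})+\sum_{w_i=0,\;w_j=1}P'_{ij}X_iv_j^r,
\end{equation}
where the nonlinear, linear and coarse errors are
\begin{align*}
\mathcal N_{ki}&=\tfrac12B_\tau(v^r,X_kv^r,A^rX_i)-X_kB_\tau(v^r,\tfrac12A^rX_i+\tfrac13X_iv^r,v^r),\\
\mathcal L_{ki}&=B_\tau(v^r,A^rX_k,A^rX_i)-B_0(v^r,A_0X_k,A_0X_i),\\
\mathcal C_{ki}&=r^{d_i+d_k-3-\kappa}[\omega_2(X_k),AX_i]\circ\Delta_r+r^{d_i-3-\kappa}X_k(S_i\circ\Delta_r).
\end{align*}
Suppose that $A$ is bounded and $|b|\le Cr^{1+\kappa}$. Then $v\circ\Delta_r=O(r^{1+\kappa})$ on compact sets, so
\begin{equation}\label{eq:coarse}
\mathcal C_{ki}=O(r^{\kappa-1}).
\end{equation}

\section{Extremal measures}\label{sec:extremal}

Let $\nu$ be an invariant measure on $\Omega$ with mean $A$ and deviation $v=x-A$. We say that $\nu$ satisfies $\mathcal H(\kappa,\mu)$ if
$$|v_j(e^{tX_i})|\le Cr^{d_j-\mu}\qquad\text{for all }r\ge1,\ |t|\le r^{d_i},\ i\le n,\ j\le m,$$
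uniformly on $\supp\nu$. By Lemma~\ref{lem:pansu}(1), $(AX_i)_j=0$ for lower pairs. Thus $A^r=A_0+O(r^{-\kappa\theta})$, where $A_0$ is the \emph{diagonal part} of $A$, which does not depend on $\kappa$. The goal of this section is the following proposition.

\begin{prop}\label{prop:start}
There is an ergodic measure $\nu$ on $\Omega$ such that $A_0$ is surjective and $\mathcal H(\kappa,\mu)$ holds for some $\kappa,\mu>0$.
\end{prop}

Throughout this section, $\kappa=\kappa_0/4$. By Proposition~\ref{prop:separation} and the Lipschitz bound, there is a $\mu\in(0,\frac12]$ such that for $r\ge1$ and $0<t\le1$,
\begin{equation}\label{eq:moduli}
|x_j^r(he^{tX_i})-x_j^r(h)|\le\begin{cases}Ct&\text{if }w_i=w_j,\\Cr^{-\mu}t^{3/4}&\text{if }w_i\ne w_j.\end{cases}
\end{equation}
Let $x^{g,r}=(x^{\phi\cdot g})^r$. Any sequence $x^{g_l,r_l}$ with $r_l\to\infty$ subconverges to a Lipschitz map $y\colon\F\to W$ whose differential $Dy$ is diagonal. We call such a $y$ a \emph{blow-down}. By Lemma~\ref{lem:pansu}(2), a diagonal homomorphism that agrees with a blow-down near $1$ is surjective.

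Fix a left-invariant distance on $\F$ that is homogeneous for the $\Delta_r$ \cite{HS}. We call its closed balls $Q(g,r)$ \emph{boxes}, and write $Q=Q(1,1)$. The \emph{excess} of $x$ on $Q(g,r)$ is
$$\epsilon(g,r)=\min_{A'\text{ diagonal}}\ \sup_Q|x^{g,r}-A'|,$$
and $A(g,r)$ denotes a minimizer. For nested boxes of comparable size, the minimizers differ by at most a constant times the excess on the larger box. We say that $Q(g',r')$ is \emph{$K$--close} to $Q(g,r)$ if $g'\in Q(g,Kr)$ and $r/K\le r'\le Kr$.

\begin{lemma}\label{lem:decay}
There are $J\ge2$ and $\alpha>0$ with the following property. Call $Q(g,r)$ \emph{bad} if $r\le J$ or $\epsilon(g,r)>1/J$. If $K\ge1$ and no box that is $K$--close to $Q(g,r)$ is bad, then $\epsilon(g,r)\le CK^{-\alpha}$.
\end{lemma}
\begin{proof}
We claim that for some $J$ the following holds. If $r\ge J$ and the excess is at most $e\le1/J$ on all boxes that are $J$--close to $Q(g,r)$, then
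$$\epsilon(g,r)\le e/2+Jr^{-\mu}.$$
This implies the lemma. Indeed, let $e_l$ be the supremum of the excess over the boxes with no $(2J)^l$--close bad box. Then $e_l\le e_0\le1/J$, and the claim gives $e_{l+1}\le e_l/2+J(2J)^{-l\mu}$.

Suppose the claim fails for every $J$. Translating, we may take $g=1$ in each counterexample. As $J\to\infty$, we have $e\to0$ and $r^{-\mu}=o(e)$. Let $A=A(1,r)$, lifted to $\spn(e_1,\dots,e_m)$, and let $v=x-A$. Along a subsequence, $A$ converges to a diagonal surjection $A_0$.

Comparing minimizers along chains of boxes, we see that the functions $v^r/e$ are locally uniformly bounded. We also see that, locally, their oscillation on boxes of radius $t\in[1/J,1]$ is $O(t(1+|\log t|))$. So they subconverge locally uniformly to a continuous function $u$. The excess of $u$ is at most $1$ on every box and at least $\frac12$ on $Q$.

We next show that the right side of \eqref{eq:star} is $o(e)$. This is clear for $\mathcal L_{ki}$. It follows from \eqref{eq:coarse} for $\mathcal C_{ki}$, and from \eqref{eq:moduli} for the last sum. The terms of $\mathcal N_{ki}$ in which no factor $v^r$ is differentiated inside $B_\tau$ are $O(e^2)$. The others are built from products $q\,X_lv_b^r$, where $q$ is linear or quadratic in $v^r$. If $w_b\ne w_l$, this product is $O(r^{-\mu})$ by \eqref{eq:moduli} and Lemma~\ref{lem:young}. If $w_b=w_l$, then $X_lv^r_b$ is bounded and tends weakly to zero, while $q/e$ converges locally uniformly. So the product is $o(e)$ in both cases.

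Thus $X_Iu=0$ for $|I|=M$, and $u$ is a polynomial. Its excess is bounded at all scales, so $u_j$ is homogeneous of degree $d_j$ for the $\Delta_r$. Since $d_j<2$, this means that $u$ is a diagonal homomorphism. Its excess on $Q$ is then zero, a contradiction.
\end{proof}

Lemma~\ref{lem:decay} leaves open the possibility that there are bad boxes of every size. The next lemma rules them out near an extreme point. Here $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:liouville}
Let $y$ be a blow-down and let $A_0$ be diagonal and surjective. Suppose that $|Dy|\le|A_0|$ almost everywhere and that, for some $\alpha>0$,
$$\sup_Q|y^{g,r}-A_0|\le Cr^{-\alpha}\qquad\text{for all }g\in\F,\ r\ge1.$$
Then $y=A_0$.
\end{lemma}
\begin{proof}
Every $y^{g,r}$ is a blow-down. Passing to the limit in \eqref{eq:star} by \eqref{eq:moduli} and Lemma~\ref{lem:young}, we find that $v=y^{g,r}-A_0+b$ satisfies
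\begin{equation}\label{eq:exact}
X_Iv=\sum P_{ki}\mathcal N_{ki}\qquad(|I|=M)
\end{equation}
for every constant $b$, where $\mathcal N_{ki}$ is formed with $B_0$ and $A_0$. For locally bounded $v$, the right side is a sum of derivatives of functions that are locally $O(|v||Dv|+|v|^2)$.

Let $q=\langle A_0-Dy,A_0\rangle$. The bound on $|Dy|$ gives $|Dy-A_0|^2\le2q$, so it suffices to show that $q=0$. Suppose not, and let $s(r)=\sup_g\fint_{Q(g,r)}q>0$. Integrating by parts against a cutoff function gives $s(r)\le Cr^{-\alpha}$. So there are $r_l\to\infty$ such that $s_l=s(r_l)$ satisfies
$$s(Kr_l)\le2K^{-\alpha/2}s_l\qquad\text{for all }K\ge1.$$
Choose $g_l$ so that the average of $q$ on $Q(g_l,r_l)$ is at least $s_l/2$. Let $v_l=y^{g_l,r_l}-A_0+b_l$ have mean zero on the unit Carnot--Carath\'eodory ball, and let $q_l=-\langle Dv_l,A_0\rangle$. Then
$$\tfrac12\fint_{Q(1,K)}|Dv_l|^2\le\fint_{Q(1,K)}q_l\le2K^{-\alpha/2}s_l,\qquad\fint_Qq_l\ge s_l/2.$$

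By the Poincar\'e inequality and Rellich's theorem on Carnot groups \cite{Jerison,GN}, the functions $v_l/\sqrt{s_l}$ subconverge in $L^2_{\mathrm{loc}}$ to some $u$. The right side of \eqref{eq:exact} is $O(s_l)$ and $s_l\to0$, so $u$ is a polynomial. The averages of $|Du|^2$ on large boxes tend to zero, so $u=0$.

It follows that the right side of \eqref{eq:exact} is in fact $o(s_l)$. Since $q_l$ is a linear combination of first derivatives of $v_l$, we get $X_Iq_l/s_l\to0$ for $|I|=M$. Thus the nonnegative measures $q_l/s_l$ subconverge to a polynomial. Its averages on large boxes tend to zero, so it vanishes. But its average on $Q$ is at least $\frac12$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
The norm of the diagonal part of the mean is a continuous convex function on the invariant probability measures on $\Omega$. It therefore attains its maximum at an ergodic measure $\nu_0$. Let $A_0$ be the diagonal part of the mean of $\nu_0$.

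If $Q'$ is a ball in exponential coordinates, the sets $g_l\Delta_{r_l}Q'$ are F{\o}lner as $r_l\to\infty$. So the average of the differential of any blow-down over $Q'$ is the diagonal part of the mean of some invariant measure. Hence $|Dy|\le|A_0|$ almost everywhere for every blow-down $y$.

The sets $\Delta_{2^l}Q'$ and their inverses form tempered F{\o}lner sequences. We apply the pointwise ergodic theorem \cite[Theorem 1.2]{Lindenstrauss} to a countable basis of balls $Q'$. This gives a $\phi\in\Omega$ such that
\begin{equation}\label{eq:generic}
x^{1,r}\to A_0\quad\text{locally uniformly as }r\to\infty.
\end{equation}
In particular, $A_0$ is surjective.

For large $R$, consider the ratio $r/(R+\dist(1,g))$ over the bad boxes $Q(g,r)$ of $\phi$. By \eqref{eq:generic}, its supremum tends to zero as $R\to\infty$. Choose a bad box $Q(g_R,r_R)$ that attains at least half of the supremum, and let $\ell=R+\dist(1,g_R)$. Since $Q(g_R,J)$ is bad, we have $r_R\ge1$.

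Let $g\in Q(g_R,\ell)$ and $r_R\le r\le\ell$. By the choice of $g_R$, a bad box centered in $Q(g,Kr)$ has radius at most $6Kr_R$. So if $r\ge7r_R$, Lemma~\ref{lem:decay} applies with $K=\sqrt{r/7r_R}$. We conclude that $\epsilon(g,r)\le C(r_R/r)^{\alpha/2}$ for all $r_R\le r\le\ell$. By \eqref{eq:generic}, $A(g,\ell)=A_0+o(1)$ uniformly in $g$. Summing over dyadic scales from $r$ to $\ell$, we obtain
\begin{equation}\label{eq:horoball}
\sup_Q|x^{g,r}-A_0|\le C(r_R/r)^{\alpha/2}+o(1)\qquad\text{as }R\to\infty.
\end{equation}

Suppose that $r_R\to\infty$ along a subsequence. Then $x^{g_R,r_R}$ subconverges to a blow-down $y$ whose excess on $Q$ is at least $1/J$. By \eqref{eq:horoball} and Lemma~\ref{lem:liouville}, $y=A_0$, a contradiction.

So $r_R$ is bounded. By \eqref{eq:horoball}, a limit $\phi'$ of the maps $\phi\cdot g_R$ satisfies $\sup_Q|x^{g,r}-A_0|\le Cr^{-\alpha/2}$ for all $g\in\F$ and $r\ge1$. This bound holds on the whole orbit closure of $\phi'$. Let $\nu$ be an ergodic measure on that orbit closure. Its mean has diagonal part $A_0$, and it satisfies $\mathcal H(\kappa,\min(\alpha/2,\kappa\theta))$.
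\end{proof}

\section{Critical exponents and the main theorem}\label{sec:proof}

Let $\nu$ be as in Proposition~\ref{prop:start}, with mean $A$ and deviation $v=x-A$. We now improve the rate of convergence by using \eqref{eq:star} with this $A$ and with $b=0$. Suprema are taken over $\supp\nu$, the norm $\|\cdot\|_2$ is that of $L^2(\nu)$, and $r\in4^\N$.

Call a test function $\chi$ \emph{oscillating} if it is orthogonal to the polynomials of degree at most $M$. By Lemma~\ref{lem:moments}, the integral $\int v^r\chi$ can then be computed from \eqref{eq:star}. The test functions that appear on the right have mean zero, and those that are paired with $S_i\circ\Delta_r$ are orthogonal to the polynomials of degree at most $1$.

Choose $\varphi\in C_c^\infty(\F)$ with $\int\varphi q=q(1)$ for all polynomials $q$ of degree at most $M$, and let
$$T_rv(g)=\int v(g\Delta_rh)\varphi(h)\,\ud h.$$
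Then $v-T_rv$ and $X_iT_rv$ are stationary. Both $(T_r-T_{4r})v$ and $r^{d_i}X_i(T_r-T_{4r})v$ are integrals of $v\circ\Delta_r$ against fixed oscillating functions.

\begin{lemma}\label{lem:reconstruct}
Let $j\le m$ and $\beta>0$. Suppose that $|\int(v_j\circ\Delta_r)\chi|\le C_\chi r^\beta$ for every oscillating $\chi$. Then $|v_j(e^{tX_i})|\le Cr^\beta$ for $|t|\le r^{d_i}$. If moreover $\beta<1$ and these integrals have $L^2$ norm at most $r^\beta\varepsilon(r)$, then $\|v_j(e^{tX_i})\|_2\le r^\beta\varepsilon(r)$ for $|t|\le r^{d_i}$.
\end{lemma}
\begin{proof}
If $d_i\le\beta$, the Lipschitz bound suffices, so assume $d_i>\beta$. Summing over the scales below $r$ gives $|v_j-T_rv_j|\le Cr^\beta$.

The functions $X_iT_rv_j$ converge uniformly on $\supp\nu$ as $r\to\infty$, and they have mean zero. The Lipschitz bound gives $X_kX_iT_rv_j=O(r^{3/2-2})$, so the limit is invariant. By ergodicity, it is zero. Summing over the scales above $r$ now gives $|X_iT_rv_j|\le Cr^{\beta-d_i}$, and the first assertion follows. The second follows in the same way, since convolution with a geometric sequence preserves square-summability.
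\end{proof}

\begin{lemma}\label{lem:bootstrap}
The measure $\nu$ satisfies $\mathcal H(\frac12,\mu)$ for every $\mu<\frac12$.
\end{lemma}
\begin{proof}
Assume $\mathcal H(\kappa,\mu)$ with $0<\mu<\kappa\le\frac12$, so that $v^r=O(r^{-\mu})$ on compact sets. Let $\partial_t$ denote differences along $X_k$. For $1\le s\le r$ and $t=(s/r)^{d_k}$, we have $\|\partial_tv_a^r\|\le Cs^{d_a-\mu}r^{-d_a}$. For smaller $t$ we use the Lipschitz bound. Summing over dyadic $t\le1$ gives $\sum_t\|\partial_tv_a^r\|\le Cr^{-\mu}$ and
$$\sum_tt^{-1}\|\partial_tv_a^r\|\,\|\partial_tv_b^r\|\le C(r^{-2\mu}+r^{d_k-d_a-d_b})\log 2r.$$
By Lemma~\ref{lem:young},
\begin{equation}\label{eq:area}
v_a^r\,X_kv_b^r=O\big((r^{-2\mu}+r^{d_k-d_a-d_b})\log2r\big),
\end{equation}
and $d_k-d_a-d_b\le\kappa-1$. In the same way,
\begin{equation}\label{eq:cubic}
v_a^rv_c^r\,X_kv_b^r=O\big(r^{-\mu}(r^{-2\mu}+r^{\kappa-1})\log2r\big).
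\end{equation}
Furthermore, $\mathcal L_{ki}=O(r^{-\mu-\kappa\theta})$ and $\mathcal C_{ki}=O(r^{\kappa-1})$. If $w_i=0$ and $w_j=1$, then $X_iv_j^r=O(r^{-\kappa})$.

Since $1-\kappa\ge\kappa$, the right side of \eqref{eq:star} is $O(r^{-\mu'})$ for every $\mu'<\min(\kappa,2\mu,\mu+\kappa\theta)$. By Lemma~\ref{lem:reconstruct}, $\mathcal H(\kappa,\mu')$ holds. Iterating, we obtain $\mathcal H(\kappa,\mu)$ for all $\mu<\kappa$.

Now let $\kappa'=\min(\frac32\kappa,\frac12)$. For all $i$ and $j$,
$$\frac{1+\kappa w_j-\kappa}{1+\kappa w_i}<\frac{1+\kappa'w_j}{1+\kappa'w_i},$$
because $(\kappa'-\kappa)(w_i-w_j)<\kappa(1+\kappa'w_i)$. So $\mathcal H(\kappa',\mu)$ holds for some $\mu>0$, and we can repeat the argument. We reach $\kappa=\frac12$ after finitely many steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holder}]
Let $\beta_j=(1+w_j)/2$. Property (1) holds because the weighting is admissible, and (2) is trivial when $\beta_j=1$. Let $\kappa=\frac12$, so that $\beta_j=d_j-\frac12$. We will show that for every oscillating $\chi$,
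\begin{equation}\label{eq:endpoint}
\Big|\int v^r\chi\Big|\le Cr^{-1/2},\qquad\Big\|\int v^r\chi\Big\|_2\le r^{-1/2}\varepsilon(r).
\end{equation}
Then (2) and (3) follow from Lemma~\ref{lem:reconstruct}, since $d_i\ge1$ and a point within distance $r$ of $1$ is reached by a bounded number of segments of length $r$.

We use the following square function estimate. If $\chi'$ is a test function of mean zero and $q\in L^2(\nu)$, then
\begin{equation}\label{eq:square}
\Big\|\int(q\circ\Delta_r)\chi'\Big\|_2\le\varepsilon(r).
\end{equation}
Indeed, the operators $\Pi_rq=\int(q\circ\Delta_r)\chi'$ satisfy $\|\Pi_r\Pi_s^*\|+\|\Pi_r^*\Pi_s\|\le C\min(r/s,s/r)$, so the Cotlar--Stein lemma applies.

Choose $\mu<\frac12$ so close to $\frac12$ that $2\mu>\frac12$ and $\mu+\theta/2>\frac12$. We go through the terms of \eqref{eq:star}. Several are $O(r^{-1/2-\delta})$ for some $\delta>0$, and so satisfy both bounds in \eqref{eq:endpoint}. These are:
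\begin{itemize}
\item $\mathcal L_{ki}$, the undifferentiated products $v_a^rv_b^r$, and the cubic terms \eqref{eq:cubic};
\item the terms \eqref{eq:area}, unless $w_k=1$ and $w_a=w_b=0$;
\item the contributions of $\omega_3$ and of $[v,\omega_2(X_i)]$ to $S_i$. For the latter, recall that $[V_0,V_2]=0$, so only the components $v_j$ with $j\le m$ appear, and these are $O(r^{3/2-\mu})$.
\end{itemize}
Three kinds of terms remain.

\emph{Stationary terms.} The last sum in \eqref{eq:star} and the first term of $\mathcal C_{ki}$ are made of functions $q\circ\Delta_r$, with $q$ bounded and stationary, multiplied by coefficients that are $O(r^{-1/2})$. They satisfy \eqref{eq:endpoint} by \eqref{eq:square}.

\emph{The terms \eqref{eq:area} with $w_k=1$ and $w_a=w_b=0$.} Let
$$q=-\sum_{s\in2^{\mathbb Z}}\frac{\partial_{-s}v_a\;\partial_sv_b}{2s}.$$
The summands are $O(\min(s,s^{(1-4\mu)/3}))$ and $\mu>\frac14$, so $q$ is a bounded stationary function. Since $r^{3/2}$ is a power of $2$, Lemma~\ref{lem:young} gives
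$$v_a^r\,X_kv_b^r=r^{-1/2}q\circ\Delta_r+O(r^{-2\mu}),$$
and \eqref{eq:square} applies again.

\emph{The terms containing $\Gamma$.} These have the form $O(r^{-2})\int\chi'\cdot(v_aq)\circ\Delta_r$. Here $a\le n$, the function $q$ is bounded and stationary, and $\chi'$ is orthogonal to the polynomials of degree at most $1$. They are $O(r^{-1/2})$ by the Lipschitz bound. It remains to show that the integral has $L^2$ norm at most $r^{3/2}\varepsilon(r)$.

By Lemma~\ref{lem:moments}, any test function orthogonal to the polynomials of degree at most $1$ can be written as $\sum X_i\chi_i$ with $\int\chi_i=0$. Apply \eqref{eq:square} to the stationary functions $X_iv_a$. We find that the integral of $v_a\circ\Delta_r$ against such a test function has $L^2$ norm at most $r^{3/2}\varepsilon(r)$. Hence $u=r^{-3/2}(T_rv_a)\circ\Delta_r$ satisfies
$$\|r^{-3/2}v_a(\Delta_rh)-u(h)\|_2\le\varepsilon(r),\qquad\|X_kX_lu(h)\|_2\le\varepsilon(r)$$
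for all $h$. Let $h_i$ denote the first-layer coordinates of $h$. Integrating along segments, we see that $r^{-3/2}v_a(\Delta_rh)$ is within $\varepsilon(r)$ in $L^2$ of
$$u(1)+\sum_iX_iu(1)\,h_i,$$
uniformly for $h\in\supp\chi'$. The coefficients $u(1)$ and $X_iu(1)$ are uniformly bounded, and the functions $\chi'$ and $h_i\chi'$ have mean zero. One more application of \eqref{eq:square} gives the required bound and completes the proof of \eqref{eq:endpoint}.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\nu$ be as in Proposition~\ref{prop:holder}. By the pointwise ergodic theorem, as in the proof of \cite[Proposition 1.2]{AY}, almost every $\psi\in\Omega$ is an ergodic quasi-isometry with limit measure $\nu$. On $H^1(\h)=V^*$, the map $\overline{\psi^*}$ is the transpose of $A$. So $A$ is surjective by \cite[Theorem 1.1]{AY}.

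By Proposition~\ref{prop:lift}, $A$ lifts to a homomorphism $\g\to\h/\gamma_4(\h)$. This homomorphism is surjective, since it is surjective on abelianizations, and it factors through $\g/\gamma_4(\g)$. The two quotients have the same dimension by Pansu's theorem, so we obtain the required isomorphism $\rho$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:three} and~\ref{cor:massey}]
By Pansu's theorem, quasi-isometric nilpotent groups have the same step. If it is at most three, then $\gamma_4=0$ and Theorem~\ref{thm:main} gives $\g\cong\h$. A finitely generated torsion-free nilpotent group is a cocompact lattice in its real Malcev completion, so Corollary~\ref{cor:three} follows.

Let $\mathfrak n$ be the Lie algebra of strictly upper triangular $4\times4$ matrices. Up to signs, a defining system for $\langle a,b,c\rangle$ is the same thing as a homomorphism from $\h$ to $\mathfrak n$ modulo its center with superdiagonal entries $a,b,c$. The product contains zero exactly when some such homomorphism lifts to $\mathfrak n$ (compare \cite{Dwyer}). All of these homomorphisms factor through $\h/\gamma_4(\h)$, and the same description applies to $\g$. Corollary~\ref{cor:massey} therefore follows from Theorem~\ref{thm:main}.
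\end{proof}

\end{document}
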